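\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{qn}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\bi}{\mathbf i}

\begin{document}

\title{The threshold for factors in pseudorandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

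\begin{abstract}
An $n$-vertex graph is \emph{$(p,\beta)$-bijumbled} if $e(A,B)$ is within $\beta\sqrt{|A||B|}$ of $p|A||B|$ for all vertex sets $A,B$. Morris proved that minimum degree $\Omega(pn)$ and $\beta=o(p^{r-1}n)$ force a $K_r$-factor, a condition known to be tight only for $r\le4$.

We identify the optimal condition for factors of an arbitrary graph $F$ at densities $p\ge n^{-\xi}$, where $\xi=\xi(F)>0$. Up to constants, an $F$-factor is forced as soon as $\beta=o(pn)$ and every vertex is forced to lie in a copy of $F$. This is a pseudorandom analogue of the Johansson--Kahn--Vu theorem. For every $r$, the threshold for a $K_r$-factor is therefore $p$ times the threshold for a single $K_{r-1}$, and in particular Morris's condition is tight for $r=5$. At arbitrary densities we locate the threshold for clique factors within a factor $O(1/p)$. The main tool is a Hall-type theorem for perfect matchings in hypergraphs of polynomially small density.
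\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $F$ be a graph on $k$ vertices. An \emph{$F$-factor} in a graph $G$ is a family of disjoint copies of $F$ which together use all vertices of $G$. There are two evident necessary conditions: $k$ must divide the order $n$ of $G$, and each vertex must lie in some copy of $F$. In extremal problems these are far from sufficient. Any minimum degree above $(1-\frac1{r-1})n$ places every vertex in a $K_r$, but the bound $(1-\frac1r)n$ of Hajnal and Szemer\'edi~\cite{HS} for a $K_r$-factor cannot be lowered. Random graphs behave differently. Johansson, Kahn and Vu~\cite{JKV} proved that, for cliques and all other strictly balanced $F$, an $F$-factor appears in $G(n,p)$ at the same threshold at which every vertex becomes covered.

We ask whether this local-to-global principle holds in \emph{pseudorandom graphs}, whose study goes back to Thomason~\cite{Tho}. Write $e(A,B)$ for the number of adjacent pairs $(a,b)\in A\times B$.

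\begin{dfn}
A graph $G$ is \emph{$(p,\beta)$-bijumbled}, where $0<p\le1$, if all $A,B\subseteq V(G)$ satisfy
\begin{equation}\label{eq:bij}
\big|e(A,B)-p|A||B|\big|\le\beta\sqrt{|A||B|}.
\end{equation}
\end{dfn}

By the expander mixing lemma, every $(n,d,\lambda)$-graph is $(d/n,\lambda)$-bijumbled. Krivelevich, Sudakov and Szab\'o~\cite{KSS} conjectured that $\lambda=o(d^2/n)$ forces a triangle factor. After progress in~\cite{ABHKP,HKMP,HKP,Nen}, Morris proved their conjecture in the following general form.

\begin{thm}[Morris~\cite{Mor}]\label{thm:morris}
Given $r\ge3$ and $c>0$, there is $\eps>0$ such that a $(p,\beta)$-bijumbled graph $G$ on $n\in r\NN$ vertices has a $K_r$-factor whenever $\delta(G)\ge cpn$ and $\beta\le\eps p^{r-1}n$.
\end{thm}

Whether the exponent $r-1$ is the right one for $r\ge4$ was left open in~\cite{Mor}. The question is tied to the following parameter, which measures how pseudorandom a clique-free graph can be:
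\[
\lambda_s(p):=\inf\{\lambda:\text{for some $N\ge1$ there is a $K_s$-free $(p,\lambda N)$-bijumbled graph on $N$ vertices}\}.
\]
We have $\lambda_2(p)=p$, and a greedy argument gives $\lambda_s(p)=\Omega(p^{s-1})$. This bound is attained, along a sequence $p\to0$, by Alon's triangle-free graphs~\cite{Alon} and by the recent $K_4$-free graphs of Han, Ihringer and Van Maldeghem~\cite{HIV}. So Theorem~\ref{thm:morris} is tight for $r=3,4$. For general $s$, the construction of Bishnoi, Ihringer and Pepe~\cite{BIP} gives only $\lambda_s(p)=O(p^{s/2})$, again along a sequence.

The value of $\lambda_s(p)$ for $s\ge5$ is a well-known open problem. Even its solution would not by itself give the threshold for factors, because the existing proofs use the greedy argument throughout. Our first theorem gives the threshold for every $r$, whatever that value may be.

\begin{thm}\label{thm:clique}
For all $r\ge3$ and $0<c\le1$ there are $\eps,\xi>0$ and $n_0$ such that a $(p,\beta)$-bijumbled graph $G$ on $n\in r\NN$ vertices, with $n\ge n_0$ and $\delta(G)\ge cpn$, has a $K_r$-factor if either
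\begin{enumerate}[label=(\roman*)]
\item\label{it:exact} $\beta\le\eps\,p\lambda_{r-1}(p)\,n$ and $p\ge n^{-\xi}$, or
\item\label{it:all} $\beta\le\eps\,p\lambda_{r}(p)\,n$.
\end{enumerate}
On the other hand,
\begin{enumerate}[label=(\roman*),resume]
\item\label{it:lower} for every $0<p\le1/2$ and all sufficiently large $n$, there is a $(p,2p\lambda_{r-1}(p)n)$-bijumbled graph on $n$ vertices, with minimum degree at least $pn/3$, in which some vertex lies in no $K_r$.
\end{enumerate}
\end{thm}

Parts \ref{it:exact} and \ref{it:lower} match up to a constant factor. Part~\ref{it:all} needs no assumption on the density, and it loses only a factor $O(1/p)$ because $\lambda_r(p)\ge p\lambda_{r-1}(p)/2$. In particular, any improvement of the greedy bound for a single clique passes to clique factors.

Call Theorem~\ref{thm:morris} \emph{tight} for $r$ if there is a constant $K$ such that, for arbitrarily small $p$, there are arbitrarily large $(p,Kp^{r-1}n)$-bijumbled graphs with $r\mid n$, minimum degree at least $pn/3$ and no $K_r$-factor. Theorem~\ref{thm:clique} shows that tightness is decided by $K_{r-1}$-free graphs. Together with~\cite{HIV}, this settles the first open case.

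\begin{cor}\label{cor:tight}
Theorem~\ref{thm:morris} is tight for $r$ if and only if $\liminf_{p\to0}\lambda_{r-1}(p)/p^{r-2}<\infty$. In particular it is tight for $r=5$.
\end{cor}

Theorem~\ref{thm:clique}\ref{it:exact} is an instance of a principle which holds for all graphs. We say that $(p,\lambda,c)$ \emph{covers} $F$ if, for all sufficiently large $N$, every vertex of every $N$-vertex $(p,\lambda N)$-bijumbled graph with minimum degree at least $cpN$ lies in a copy of $F$. Our main result is the following.

\begin{thm}\label{thm:main}
For every graph $F$ on $k\ge3$ vertices and all $0<c'<c\le1$ there are $\eps,\xi>0$ and $n_0$ such that the following holds for $n\in k\NN$ with $n\ge n_0$. If $n^{-\xi}\le\lambda\le p$ and $(p,\lambda,c')$ covers $F$, then every $n$-vertex $(p,\eps\lambda n)$-bijumbled graph with minimum degree at least $cpn$ has an $F$-factor.
\end{thm}

A graph with an uncovered vertex has no factor, so Theorem~\ref{thm:main} is optimal for every $F$, up to the constant $\eps$ and the arbitrarily small gap between $c'$ and $c$. Some restriction like $\lambda\le p$ is needed, since a graph with $\beta=O_k(pn)$ can have all its edges meeting a set of fewer than $n/k$ vertices. The covering hypothesis always holds for some $\lambda=\Omega(p^{k-1})$, so the restriction $\lambda\ge n^{-\xi}$ amounts to a polynomial lower bound on $p$. Here is one explicit consequence of the proof.

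\begin{cor}\label{cor:singleton}
Let $r\ge3$, and let $F$ be a graph on $k\ge3$ vertices with a proper $r$-colouring in which some colour is used exactly once. Then Theorem~\ref{thm:clique}\ref{it:exact} holds for $F$-factors, with $n\in k\NN$ and constants depending on $F$. In particular $\beta\le\eps p^{r-1}n$ suffices when $p\ge n^{-\xi}$.
\end{cor}

By Theorem~\ref{thm:clique}\ref{it:lower}, the condition is optimal whenever each vertex of $F$ lies in a $K_r$. For example, the optimal exponents for $K_{1,a,b}$, $K_{1,a,b,c}$ and $K_{1,a,b,c,d}$ are $2$, $3$ and $4$, whatever the part sizes.

These results come from a sufficient condition for perfect matchings in $k$-uniform hypergraphs (\emph{$k$-graphs}) which makes no reference to pseudorandomness.

\begin{dfn}
Let $\cH$ be a $k$-graph on $n$ vertices. A set $X$ \emph{$D$-blocks} a vertex $v$ if fewer than $D$ edges $e\ni v$ satisfy $(e\setminus\{v\})\cap X=\emptyset$. We call $\cH$ a \emph{$D$-expander} if every set $X$ with $|X|\le\frac{k}{k+1}n$ $D$-blocks at most $\frac{|X|}{k+1}$ vertices.
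\end{dfn}

\begin{thm}\label{thm:hall}
Let $k\ge3$ and $\xi_k:=1/(120k^4)$, and let $n\in k\NN$ be sufficiently large. Then every $k$-graph on $n$ vertices which is an $n^{k-1-\xi_k}$-expander has a perfect matching.
\end{thm}

The bound $|X|/(k+1)$ cannot be relaxed to $|X|/C$ for a constant $C<k-1$. To see this, take disjoint sets $Y,Z$ with $|Y|=\lfloor n/(4k)\rfloor$ and $|Z|=\lfloor|Y|/(k-1)\rfloor+1$. Let the edges be the $k$-sets avoiding $Z$, together with those having one vertex in $Z$ and the rest in $Y$.

The closest precedent for Theorem~\ref{thm:main} is in the dense setting. Addressing a problem of Lenz and Mubayi~\cite{LM}, Ding, Han, Sun, Wang and Zhou~\cite{DHSWZ} showed that covering and factors are equivalent in quasirandom hypergraphs of constant density. There $\beta$ is arbitrarily small compared with the density, and the question is which $F$ appear at all. General criteria for perfect matchings in dense hypergraphs were developed by Keevash and Mycroft~\cite{KM}, Han~\cite{Han} and Lang~\cite{Lang}. The condition in Theorem~\ref{thm:hall} resembles that of Haxell's theorem~\cite{Hax}, which matches a given set of vertices but leaves others uncovered.

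Our results have two limitations. We do not compute $\lambda_s(p)$ for $s\ge5$. Also, the exact results require $p\ge n^{-\xi}$, so they do not contain Theorem~\ref{thm:morris} for the sparsest graphs.

\section{Proof of main theorems}\label{sec:proofmain}

The proof of Theorem~\ref{thm:morris} relies on finding cliques with one vertex in each of several prescribed sets, and on finding $(r-1)$-cliques with large common neighbourhoods. The covering hypothesis provides neither. It gives a copy of $F$ through a chosen vertex, but we cannot choose the role of that vertex or place the other vertices individually. It also gives no count of the copies.

We proceed in two steps. First we apply the hypothesis to small random subgraphs of $G$. This shows that $\cH_F(G)$, the $k$-graph of vertex sets of copies of $F$ in $G$, is an expander. Then we construct absorbers from expansion alone. For the first step it is convenient to allow homomorphic copies.

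\begin{dfn}
We say that $(p,\lambda,c)$ \emph{weakly covers} $F$ if the following holds for every $N$. Whenever $\Gamma$ is an $N$-vertex $(p,\lambda N)$-bijumbled graph with $\delta(\Gamma)\ge cpN$, and $Y\subseteq V(\Gamma)$ has $|Y|\ge cpN$, there are $x\in V(F)$ and a homomorphism $F-x\to\Gamma$ mapping $N_F(x)$ into $Y$.
\end{dfn}

\begin{prop}\label{prop:expansion}
For every graph $F$ on $k\ge3$ vertices, all $0<c'<c\le1$ and all $0<\sigma<1$, there are $\eps,\xi>0$ such that the following holds for large $n$. Suppose that $n^{-\xi}\le\lambda\le p$ and that $(p,\lambda,c')$ weakly covers $F$. If $G$ is an $n$-vertex $(p,\eps\lambda n)$-bijumbled graph with $\delta(G)\ge cpn$, then $\cH_F(G)$ is an $n^{k-1-\sigma}$-expander.
\end{prop}

We prove this in Section~\ref{sec:expansion}. Theorem~\ref{thm:hall} is proved in Sections~\ref{sec:absorbers} and~\ref{sec:final}, and Theorem~\ref{thm:clique}\ref{it:all} in Section~\ref{sec:all}. The remaining results follow quickly, using Facts~\ref{fact:lambda} and~\ref{fact:blowup} below.

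\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $c'':=(c+c')/2$. By Proposition~\ref{prop:expansion} with $\sigma=\xi_k$ and Theorem~\ref{thm:hall}, it suffices to show that $(p,\lambda/2,c'')$ weakly covers $F$.

Let $\Gamma$ and $Y$ be as in the definition. Take the $t$-blow-up of $\Gamma$ and add a vertex $v$ joined to the blow-up of $Y$, obtaining a graph on $N'=tN+1$ vertices. For nonempty $A,B$, the pairs containing $v$ contribute at most $|A|+|B|\le2\sqrt{N'}\sqrt{|A||B|}$ to the left side of~\eqref{eq:bij}. By Fact~\ref{fact:blowup}, for large $t$ the new graph is $(p,\lambda N')$-bijumbled, and its minimum degree is at least $c'pN'$. So $v$ lies in a copy of $F$. Projecting the other vertices of this copy to $\Gamma$ gives the required homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clique}\ref{it:exact} and Corollary~\ref{cor:singleton}]
Let $x$ be the only vertex of its colour in $F$, so that $F-x$ has a homomorphism to $K_{r-1}$. Put $\lambda:=cp\lambda_{r-1}(p)/4$. If $\Gamma$ is $(p,\lambda N)$-bijumbled and $|Y|\ge cpN/2$, then $\Gamma[Y]$ is $(p,\lambda_{r-1}(p)|Y|/2)$-bijumbled and hence contains a $K_{r-1}$. Thus $(p,\lambda,c/2)$ weakly covers $F$. By Fact~\ref{fact:lambda} we have $c2^{1-r}p^{r-1}\le\lambda\le p$. So for small $\xi$ we can apply Proposition~\ref{prop:expansion} and then Theorem~\ref{thm:hall}.
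\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clique}\ref{it:lower} and Corollary~\ref{cor:tight}]
Take a $K_{r-1}$-free $(p,\frac32\lambda_{r-1}(p)N)$-bijumbled graph on $N$ vertices. Place its $\lfloor pn/N\rfloor$-blow-up on a set $Y$, and let $v\notin Y$ have neighbourhood exactly $Y$. Make every pair which avoids $v$ and is not inside $Y$ an edge independently with probability $p$. Then $v$ is in no $K_r$, and with high probability the minimum degree is at least $pn/3$.

By Fact~\ref{fact:blowup}, the pairs inside $Y$ contribute at most $\frac32p\lambda_{r-1}(p)n\sqrt{|A||B|}$ to the left side of~\eqref{eq:bij}. By Hoeffding's inequality and a union bound over all $A,B$, with high probability the other pairs contribute at most $\min\{|A||B|,O(n^{3/2})\}=O(n^{3/4})\sqrt{|A||B|}$. This proves~\ref{it:lower}.

The equivalence in Corollary~\ref{cor:tight} follows from \ref{it:exact} and~\ref{it:lower}. Finally, \cite[Theorem~1.1]{HIV} gives $K_4$-free $(N,d,\lambda)$-graphs with $d=\Theta(N^{4/5})$ and $\lambda=O(\sqrt d)$ for infinitely many $N$. Hence $\lambda_4(p)=O(p^3)$ for $p=d/N$.
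\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
The \emph{link} of a vertex $v$ in a $k$-graph is the family of $(k-1)$-sets which form an edge with $v$. A vertex set is \emph{matchable} if it can be partitioned into edges. An \emph{absorber} for a $k$-set $R$ is a set $A$, disjoint from $R$, such that both $A$ and $A\cup R$ are matchable. A \emph{switcher} for distinct vertices $u,u'$ is a set $S$, containing neither, such that both $S\cup\{u\}$ and $S\cup\{u'\}$ are matchable. We write $\|x\|$ for the distance from $x\in\RR/\ZZ$ to $0$, and $y^+$ for $\max\{y,0\}$. Throughout, $n$ is large in terms of all constants.

\subsection{Properties of bijumbled graphs}
Induced subgraphs of $(p,\beta)$-bijumbled graphs are $(p,\beta)$-bijumbled. The next fact follows by applying~\eqref{eq:bij} to $X$ and the set of vertices being counted.

\begin{fact}\label{fact:deg}
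Let $G$ be an $n$-vertex $(p,\beta)$-bijumbled graph, let $X\subseteq V(G)$ and let $\eta>0$.
\begin{enumerate}[label=(\alph*)]
\item\label{it:low} If $X\ne\emptyset$, at most $\beta^2/(\eta^2p^2|X|)$ vertices have fewer than $(1-\eta)p|X|$ neighbours in $X$.
\item\label{it:high} If $|X|\le\eta n/2$, at most $4\beta^2|X|/(\eta pn)^2$ vertices have at least $\eta pn$ neighbours in $X$.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:lambda}
We have $\lambda_2(p)=p$, and $p\lambda_{s-1}(p)/2\le\lambda_s(p)\le p$ for $s\ge3$. Hence $\lambda_s(p)\ge2^{2-s}p^{s-1}$.
\end{fact}

\begin{proof}
Edgeless graphs give the first statement and the upper bound. Let $\Gamma$ be $K_s$-free and $(p,\lambda N)$-bijumbled with $\lambda<p/2$. Some vertex has degree $N'\ge pN/2$. Its neighbourhood is $K_{s-1}$-free and $(p,2\lambda N'/p)$-bijumbled, so $\lambda\ge p\lambda_{s-1}(p)/2$.
\end{proof}

The \emph{$t$-blow-up} of a graph replaces each vertex by an independent set of size $t$ and each edge by a complete bipartite graph.

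\begin{fact}\label{fact:blowup}
The $t$-blow-up of a $(p,\beta)$-bijumbled graph $\Gamma$ is $(p,t\beta)$-bijumbled.
\end{fact}

\begin{proof}
Given sets $A,B$ in the blow-up, choose independent random sets $A',B'\subseteq V(\Gamma)$, including each vertex with probability equal to the proportion of its copies lying in $A$ or $B$ respectively. Then $e(A,B)-p|A||B|=t^2\,\EE[e(A',B')-p|A'||B'|]$, and $\EE\sqrt{|A'||B'|}\le\sqrt{|A||B|}/t$.
\end{proof}

\subsection{Probabilistic inequalities}
We use Chernoff's bound, and Hoeffding's inequality~\cite{Hoe} in the following form. If $w$ elements of a finite set are sampled uniformly, with or without replacement, then the sample mean of a function with values in $[-1,1]$ differs from its mean by more than $\zeta$ with probability at most $2e^{-\zeta^2w/2}$.

The next standard fact follows by applying Jensen's inequality in each coordinate in turn.

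\begin{fact}\label{fact:box}
Let $\cF\subseteq U^j$ have density $\alpha$. For each $i\le j$, choose a list of $t_i$ independent uniform elements of $U$. With probability at least $\alpha^{t_1\cdots t_j}$, every $j$-tuple whose $i$th entry comes from the $i$th list for all $i$ belongs to $\cF$.
\end{fact}

\subsection{Perfect fractional matchings}
Expansion is stable under small deletions.

\begin{obs}\label{obs:delete}
Let $\cH$ be an $n$-vertex $k$-graph which is a $D$-expander. Delete $m$ vertices, and then delete some edges, at most $D'$ at each remaining vertex. If $D-mn^{k-2}-D'\ge1$, the result is a $1$-expander.
\end{obs}

A \emph{perfect fractional matching} is a nonnegative weighting of the edges in which the weights at each vertex sum to $1$. As in~\cite{KSS}, we find one by duality.

\begin{lem}\label{lem:frac}
Every $1$-expander has a perfect fractional matching.
\end{lem}

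\begin{proof}
Otherwise Farkas' lemma gives $y\colon V\to\RR$ with nonnegative sum on every edge and negative total sum. For $s>0$ let $X_s:=\{v:y_v\ge s\}$ and $Z_s:=\{v:y_v\le-(k-1)s\}$. Every edge meeting $Z_s$ also meets $X_s$, so $X_s$ $1$-blocks each vertex of $Z_s$. If $|X_s|\le kn/(k+1)$ then $|Z_s|\le|X_s|/(k+1)$. If not, then $|Z_s|\le n-|X_s|\le|X_s|/k$. Therefore
\[
\sum_v(-y_v)^+=(k-1)\int_0^\infty|Z_s|\,ds\le\int_0^\infty|X_s|\,ds=\sum_vy_v^+,
\]
a contradiction.
\end{proof}

\subsection{Matchings in hypergraphs}
The following is the case $\gamma=1/(4k^2)$ of \cite[Theorem~3.12]{Mor}. It builds on~\cite{HKP} and on a theorem of Kostochka and R\"odl~\cite{KR}.

\begin{thm}\label{thm:nibble}
Let $k\ge3$, and let $\cH$ be a $k$-graph on $N$ vertices with $N$ large. Suppose that, for every graph $J$ on $V(\cH)$ with maximum degree at most $N^{1/4}$, the edges of $\cH$ containing no edge of $J$ support a perfect fractional matching. Then $\cH$ has a matching which misses at most $N^{1-1/(4k^2)}$ vertices.
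\end{thm}

In Section~\ref{sec:all} we also need a weak form of Haxell's theorem.

\begin{thm}[Haxell~\cite{Hax}]\label{thm:haxell}
Let $(\mathcal A_i)_{i\in I}$ be finitely many families of sets of size at most $s$. Suppose that, for every nonempty $I'\subseteq I$ and every set $X$ with $|X|\le2s|I'|$, some $\mathcal A_i$ with $i\in I'$ has a member disjoint from $X$. Then there are pairwise disjoint sets $A_i\in\mathcal A_i$ for $i\in I$.
\end{thm}

\subsection{Templates}
Montgomery~\cite{Mon} proved the following; see also \cite[Theorem~3.14]{Mor}.

\begin{thm}\label{thm:template}
For all large $t$ there is a bipartite graph with maximum degree at most $40$ and classes $I$ and $J_1\cup J_2$, where $|I|=3t$ and $|J_1|=|J_2|=2t$, which has a perfect matching after any $t$ vertices of $J_2$ are removed.
\end{thm}

We use it as in~\cite{NP}. To \emph{place} this template in a $k$-graph, identify $J_1\cup J_2$ with $4t$ vertices, and choose disjoint $(k-1)$-sets $S_i$ for $i\in I$ among the other vertices. Let $Q$ be the set of all $(3k+1)t$ vertices involved. The \emph{requests} are the at most $120t$ sets $S_i\cup\{j\}$, where $ij$ is an edge of the template. Each vertex lies in at most $40$ requests.

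\begin{obs}\label{obs:template}
Suppose that the requests have pairwise disjoint absorbers avoiding $Q$, and let $A$ be the union of $Q$ and these absorbers. Then $A\setminus Z$ is matchable for every $Z\subseteq J_2$ with $|Z|=t$. In particular $|A|\equiv t\pmod k$.
\end{obs}

Indeed, take a perfect matching of the template with $Z$ removed. Match each request of that matching together with its absorber, and match the remaining absorbers on their own.

\section{From covering to expansion}\label{sec:expansion}

\subsection{Random subgraphs}
We show that small random subgraphs inherit bijumbledness. The argument adapts the sampling method for cut norms of~\cite{AVKK}. Linear penalty terms let us treat all set sizes at once, without a logarithmic loss.

\begin{lem}\label{lem:sample}
Let $\tau>0$ and let $n$ be large. Let $G$ be an $n$-vertex $(p,\lambda n)$-bijumbled graph, and let $W$ be a uniformly random set of $w\ge n^\tau$ vertices. With probability at least $3/4$, the graph $G[W]$ is $(p,(\lambda+3w^{-1/20})w)$-bijumbled.
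\end{lem}

\begin{proof}
Put $\zeta:=w^{-1/10}$ and $s:=\lceil\zeta^{-3}\rceil$. Let $\mu$ and $\nu$ be the uniform measures on $V=V(G)$ and on $W$. Let $M(u,v)$ be one of the two functions $\pm(1_{uv\in E(G)}-p)$. For integers $1\le a,b\le w$ put $x:=\frac\lambda2\sqrt{b/a}$ and $y:=\frac\lambda2\sqrt{a/b}$, and define
\[
\Phi_\mu(A,B):=\EE_{u,v\sim\mu}\big[1_A(u)1_B(v)M(u,v)\big]-x\mu(A)-y\mu(B).
\]
Define $\Phi_\nu$ in the same way. Since $4xy=\lambda^2$, inequality~\eqref{eq:bij} and the AM--GM inequality give $\Phi_\mu(A,B)\le0$ for all $A,B\subseteq V$.

Set $M(u,*):=0$ for a new symbol $*$. For each choice of the sign, of $a,b$ and of $Y\in(V\cup\{*\})^s$, define
\[
g_Y(u):=\frac1s\sum_{i=1}^sM(u,Y_i),\qquad A':=\{u\in V:g_Y(u)>x\},\qquad h(v):=\EE_{u\sim\mu}\big[1_{A'}(u)M(u,v)\big].
\]
Consider all the resulting functions $1_{A'}$, $(h-y)^+$ and $1_{A'}M(\cdot,v)$ with $v\in V$. They do not depend on $W$, they take values in $[-1,1]$, and there are $\exp(O(w^{3/10}\log n))$ of them. By Hoeffding's inequality, with probability at least $3/4$ each has $\nu$-mean within $\zeta$ of its $\mu$-mean. Fix such a $W$.

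Let $A,B\subseteq W$ be nonempty, take $a=|A|$ and $b=|B|$, and fix either sign. We claim that $\Phi_\nu(A,B)\le5\zeta$. This is clear if $x\ge1$, so assume $x<1$. Let $g(u):=\EE_{v\sim\nu}[1_B(v)M(u,v)]$. Sample $s$ elements of $W$ and replace those outside $B$ by $*$. As $2ne^{-\zeta^2s/2}<1$, some outcome $Y$ has $|g_Y-g|\le\zeta$ on all of $V$. For this $Y$ we have $1_A(g-x)\le1_{A'}(g-x)+2\zeta$ pointwise, and also $\EE_\nu[1_{A'}g]\le\EE_\nu[1_Bh]+\zeta$. Hence
\begin{align*}
\Phi_\nu(A,B)&=\EE_\nu[1_A(g-x)]-y\nu(B)\le\EE_\nu[1_B(h-y)]-x\nu(A')+3\zeta\\
&\le\EE_\mu[(h-y)^+]-x\mu(A')+5\zeta=\Phi_\mu(A',\{h>y\})+5\zeta\le5\zeta.
\end{align*}
Put $z:=\sqrt{\nu(A)\nu(B)}$, so that $x\nu(A)+y\nu(B)=\lambda z$. Using both signs, we obtain
\[
w^{-2}\big|e(A,B)-p|A||B|\big|\le\min\{z^2,\lambda z+5\zeta\}\le(\lambda+\sqrt{5\zeta})z.\qedhere
\]
\end{proof}

\subsection{Restoring the minimum degree}
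The covering hypothesis concerns graphs with large minimum degree. After removing a set $X$, we therefore pass to a suitable subgraph.

\begin{lem}\label{lem:core}
For all $k\ge3$ and $0<c_1<c\le1$ there is $\eps>0$ such that the following holds for large $n$. Let $G$ be an $n$-vertex $(p,\eps pn)$-bijumbled graph with $\delta(G)\ge cpn$, and let $|X|\le kn/(k+1)$. Then there are sets $B$ and $U\subseteq V(G)\setminus(X\cup B)$, with $|B|\le|X|/(k+1)$ and $|U|\ge n/(2k+2)$, such that every vertex outside $B$ has at least $c_1p|U|$ neighbours in $U$.
\end{lem}

\begin{proof}
Put $\eta:=(c-c_1)/(k+2)$. We first claim that for every $Z$ with $|Z|\le\eta n/8$ there is a set $Z'$, with $|Z'|\le|Z|/(k+1)$, such that each vertex outside $Z'$ has fewer than $\eta pn$ neighbours in $Z\cup Z'$.

Start with $Z'=\emptyset$ and repeatedly add a vertex violating this property. Suppose that $|Z'|$ reaches $b:=\lfloor|Z|/(k+1)\rfloor+1$. Then $|Z\cup Z'|\le\min\{(k+2)b,\eta n/2\}$, so
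\[
\eta pnb\le e(Z',Z\cup Z')\le\eta pnb/2+\eps pnb\sqrt{k+2}.
\]
This is false for small $\eps$, which proves the claim.

If $|X|\le\eta n/8$, apply the claim with $Z=X$, and put $B:=Z'$ and $U:=V(G)\setminus(X\cup B)$. Every vertex outside $B$ has at least $(c-\eta)pn\ge c_1p|U|$ neighbours in $U$.

Otherwise let $U_0:=V(G)\setminus X$, and let $Z$ be the set of vertices with fewer than $(1-\eta)p|U_0|$ neighbours in $U_0$. Fact~\ref{fact:deg}\ref{it:low} gives $|Z|\le(k+1)\eps^2n/\eta^2$. Apply the claim, and put $B:=Z\cup Z'$ and $U:=U_0\setminus B$. Both size bounds hold for small $\eps$. Every vertex outside $B$ has at least
\[
(1-\eta)p|U_0|-\eta pn\ge(1-(k+2)\eta)p|U_0|\ge c_1p|U|
\]
neighbours in $U$.
\end{proof}

\subsection{Counting rooted copies}

\begin{proof}[Proof of Proposition~\ref{prop:expansion}]
Put $c_1:=(c+c')/2$, $\tau:=\sigma/(k2^{k+2})$ and $\xi:=\tau/30$. Take $\eps\le1/(4k+4)$ small enough for Lemma~\ref{lem:core}. Given $X$ with $|X|\le kn/(k+1)$, let $B$ and $U$ be as in that lemma, and fix $v\notin B$. It suffices to find $n^{k-1-\sigma}$ edges of $\cH_F(G)$ containing $v$ whose other vertices lie in $U$.

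The graph $G[U]$ is $(p,\lambda|U|/2)$-bijumbled. Let $W$ be a uniformly random subset of $U$ of size $w:=\lceil n^\tau\rceil$. We have $p\ge\lambda\ge w^{-1/30}$. So, by Lemma~\ref{lem:sample} and Hoeffding's inequality, with probability at least $1/2$ the graph $G[W]$ is $(p,\lambda w)$-bijumbled and each vertex of $U\cup\{v\}$ has at least $c'pw$ neighbours in $W$. In that event, weak covering gives $x\in V(F)$ and a homomorphism $F-x\to G[W]$ mapping $N_F(x)$ into $N_G(v)$.

There are boundedly many possibilities for $x$ and for the partition $P_1,\dots,P_j$ of $V(F-x)$ into the fibres of this homomorphism. So one of them occurs with probability $\Omega(1)$. For that choice, let $\cF$ be the set of tuples $(u_1,\dots,u_j)$ of distinct vertices of $U$ for which sending each $P_i$ to $u_i$ gives such a homomorphism into $G[U]$. Each tuple lies in $W$ with probability at most $(w/|U|)^j$. Thus $\cF$ has density $\Omega(w^{-k})$ in $U^j$.

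Apply Fact~\ref{fact:box} with $t_i=|P_i|$, noting that $t_1\cdots t_j\le2^k$. When all the tuples lie in $\cF$, sending the vertices of $P_i$ to the entries of the $i$th list is again a homomorphism $F-x\to G[U]$ mapping $N_F(x)$ into $N_G(v)$. Hence there are
\[
\Omega\big(w^{-k2^k}|U|^{k-1}\big)=\Omega\big(n^{k-1-\sigma/4}\big)
\]
such homomorphisms. Only $O(n^{k-2})$ of them use $v$ or fail to be injective. Each of the others gives an edge of the required kind, and each edge arises at most $k!$ times.
\end{proof}

\section{Absorbers from expansion}\label{sec:absorbers}

In this section and the next, $\cH$ is a $k$-graph on a set $V$ of $n$ vertices which is a $\rho n^{k-1}$-expander, where $\rho:=n^{-\xi_k}$. Taking $X=\emptyset$ shows that every link has at least $\rho n^{k-1}$ members. Put $b:=\rho^{3k+8}n$. Our aim is the following.

\begin{prop}\label{prop:absorbers}
There is $V^*\subseteq V$ with $|V\setminus V^*|\le5\rho^2n$ such that, for every $k$-set $R\subseteq V^*$ and every set $B$ with $|B|\le b/2$, there is an absorber for $R$ which avoids $B$ and has at most $\rho^{-3k-17}$ vertices.
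\end{prop}

We follow the lattice viewpoint of~\cite{KM,Han}. The vertices are split into classes, within which they can be switched, and it remains to express $R$ as an integer combination of edges at the level of classes. Here the number of classes is a power of $n$, and the combination has to be polynomially short. We obtain it by Fourier analysis, after showing that expansion excludes even approximate divisibility obstructions.

\subsection{Switchers}
Call two vertices \emph{twins} if their links share at least $\rho^3n^{k-1}$ sets. Among any $m:=\lceil2/\rho\rceil$ vertices there are two twins. Otherwise the union of their links would have at least $(m\rho-\binom m2\rho^3)n^{k-1}>n^{k-1}$ members.

Consider the graph joining twins. Repeatedly delete a vertex with fewer than $\rho^3n$ remaining neighbours. The deleted vertices induce a $\lceil\rho^3n\rceil$-colourable graph, so there are at most $m\lceil\rho^3n\rceil\le4\rho^2n$ of them.

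We next split what remains into highly connected pieces, as in~\cite{BFKM}. While some component can be disconnected by deleting at most $\rho^7n$ vertices, delete them. During the first $3\rho^{-3}$ such steps the minimum degree stays at least $\rho^3n/2$, so there are at most $2\rho^{-3}$ components. Each step increases the number of components, so the process ends within $2\rho^{-3}$ steps.

Call the final components $V_1,\dots,V_N$ the \emph{classes}, and let $V^*$ be their union. Then
\[
N\le2\rho^{-3},\qquad|V_i|\ge\rho^3n/2,\qquad|V\setminus V^*|\le5\rho^2n.
\]
The switchers below are the diamond paths used in~\cite{Kri,Nen,Mor}.

\begin{lem}\label{lem:switch}
Let $u,u'$ be distinct vertices of one class and let $|B|\le\rho^7n$. Then there is a switcher for $u,u'$ which avoids $B$ and has at most $9k\rho^{-3}$ vertices.
\end{lem}

\begin{proof}
After deleting $B\setminus\{u,u'\}$, the twin graph on the class is connected and has minimum degree at least $\rho^3n/3$. Let $u=u_0,\dots,u_\ell=u'$ be a shortest path in it. The neighbourhoods of $u_0,u_3,u_6,\dots$ are disjoint, so $\ell\le9\rho^{-3}$.

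For $1\le i\le\ell$, choose a set $T_i$ in the links of both $u_{i-1}$ and $u_i$, avoiding $B$, the path and the earlier choices. This is possible, since the forbidden vertices meet at most $2\rho^7n^{k-1}$ sets. Let $S$ consist of all the $T_i$ and the inner vertices of the path. The edges $T_i\cup\{u_{i-1}\}$ partition $S\cup\{u\}$, and the edges $T_i\cup\{u_i\}$ partition $S\cup\{u'\}$.
\end{proof}

\subsection{Approximate divisibility obstructions}
The \emph{type} of a set $R\subseteq V^*$ is the vector $\bi(R):=(|R\cap V_i|)_{i\le N}\in\ZZ^N$. Let $\cE$ be the set of types possessed by more than $bn^{k-1}$ edges of $\cH[V^*]$. Call the edges of $\cH[V^*]$ whose types are not in $\cE$ \emph{rare}.

There are at most $N^kbn^{k-1}\le2^k\rho^8n^k$ rare edges. So at most $\rho^5n$ vertices lie in more than $\rho^2n^{k-1}$ of them. Delete these vertices from $V^*$, and delete all rare edges. By Observation~\ref{obs:delete} we obtain a $1$-expander $\cH'$ on a set $V'\subseteq V^*$, all of whose edges have types in $\cE$. Every class has at least $\rho^3n/3$ vertices in $V'$. Note that $1\le|\cE|\le N^k$.

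The next lemma is the main use of expansion. It starts from the idea behind Erd\H os's construction of large sum-free sets~\cite{Erd}, which is to look at the vertices mapped into a short arc of the circle.

\begin{lem}\label{lem:char}
Let $\theta\in(\RR/\ZZ)^N$ satisfy $\|\theta\cdot\bi\|\le\rho^4$ for all $\bi\in\cE$. Then $\|\theta\cdot\bi(R)\|\le1/6$ for every $k$-set $R\subseteq V^*$.
\end{lem}

\begin{proof}
Put $\nu:=\rho^4$ and $n':=|V'|$, and write $\theta(v):=\theta_i$ for $v\in V_i$. For $a\in\RR/\ZZ$ and $s\ge0$ let
\[
U(a,s):=\{v\in V':\|\theta(v)-a\|\le s\}.
\]
If $v$ forms an edge of $\cH'$ with $k-1$ vertices of $U(a,s)$, then $v\in U((1-k)a,(k-1)s+\nu)$. Every vertex of $V'$ outside the latter set is therefore $1$-blocked by $V'\setminus U(a,s)$. So, whenever $|U(a,s)|\ge n'/(k+1)$,
\begin{equation}\label{eq:arcs}
\big|V'\setminus U((1-k)a,(k-1)s+\nu)\big|\le\frac{|V'\setminus U(a,s)|}{k+1}.
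\end{equation}

Choose $(a,s)$ with $|U(a,s)|\ge n'/(k+1)$ and with $s$ as small as possible. By~\eqref{eq:arcs}, some arc of radius $(k-1)s+\nu$ contains the values of at least $kn'/(k+1)$ vertices. Split it into $k$ equal arcs. One of these contains the values of at least $n'/(k+1)$ vertices. By minimality $ks\le(k-1)s+\nu$, so $s\le\nu$.

Iterating~\eqref{eq:arcs} now gives, for every $j\ge0$, a point $a_j$ with
\[
|V'\setminus U(a_j,k^j\nu)|\le n/(k+1)^j.
\]
Take the least $j$ with $(k+1)^j>3\rho^{-3}$. Then every class meets $U(a_j,k^j\nu)$. Hence all coordinates of $\theta$ are within $k^j\nu\le3(k+1)\rho$ of $a_j$. Comparing $R$ with any edge of $\cH'$ gives $\|\theta\cdot\bi(R)\|\le\nu+6k(k+1)\rho\le1/6$.
\end{proof}

\subsection{Short integer combinations}
To find a short combination, we show that a random walk reaches its target with positive probability. This way of proving existence is in the spirit of Kuperberg, Lovett and Peled~\cite{KLP}.

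\begin{lem}\label{lem:lattice}
For every $k$-set $R\subseteq V^*$, the vector $\bi(R)$ is a sum of at most $M:=\lceil\rho^{-3k-13}\rceil$ vectors of the form $\pm\bi$ with $\bi\in\cE$.
\end{lem}

\begin{proof}
Let $S$ be a sum of $M$ independent steps. Each step is $0$ with probability $1/2$, and otherwise is a uniform element of $\cE$ with a uniform sign. The characteristic function of a step is
\[
\varphi(\theta)=\frac1{|\cE|}\sum_{\bi\in\cE}\cos^2(\pi\,\theta\cdot\bi)\in[0,1].
\]
Fourier inversion gives $\PP[S=\mathbf x]=\int\varphi(\theta)^M\cos(2\pi\,\theta\cdot\mathbf x)\,d\theta$, the integral being over $(\RR/\ZZ)^N$. Put $I:=\int\varphi^M$. Every value of $S$ has probability at most $I$, and $S$ takes at most $(2kM+1)^N$ values. Thus
\[
I\ge(2kM+1)^{-N}\ge\exp\big(-O(\rho^{-3}\log(1/\rho))\big)>3\exp(-\rho^{-4}).
\]

If $\|\theta\cdot\bi\|>\rho^4$ for some $\bi\in\cE$, then $\varphi(\theta)\le1-\rho^8N^{-k}$, because $\sin^2(\pi y)\ge4\|y\|^2$. In this case $\varphi(\theta)^M\le\exp(-\rho^{-4})$. For all other $\theta$, Lemma~\ref{lem:char} gives $\cos(2\pi\,\theta\cdot\bi(R))\ge1/2$. Consequently
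\[
\PP[S=\bi(R)]\ge\tfrac12I-\tfrac32\exp(-\rho^{-4})>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:absorbers}]
Fewer than $b\le\rho^7n$ vertices will be forbidden at any point of the construction. By the definition of $\cE$, each type in $\cE$ has an edge avoiding any given $b$ vertices. So Lemma~\ref{lem:lattice} lets us greedily choose vertex-disjoint matchings $\cM^+$ and $\cM^-$ in $\cH[V^*]$, avoiding $B\cup R$ and with at most $M$ edges in total, such that
\[
\bi(R)+\bi(V(\cM^-))=\bi(V(\cM^+)).
\]
Fix a bijection $f\colon R\cup V(\cM^-)\to V(\cM^+)$ which preserves classes. By Lemma~\ref{lem:switch}, choose pairwise disjoint switchers $S_u$ for the pairs $u,f(u)$, avoiding $B$, $R$ and both matchings.

Let $A$ be the union of these switchers and the two matchings. Then $|A|\le kM(1+9k\rho^{-3})\le\rho^{-3k-17}$. The set $A$ is partitioned by the edges of $\cM^-$ and the matchable sets $S_u\cup\{f(u)\}$. The set $A\cup R$ is partitioned by the edges of $\cM^+$ and the matchable sets $S_u\cup\{u\}$.
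\end{proof}

\section{The final absorption}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:hall}]
Let $V^*$ be given by Proposition~\ref{prop:absorbers}. Put
\[
\gamma:=1/(4k^2),\qquad q:=\rho^{15k}=n^{-\gamma/(2k)},\qquad t:=k\lceil2qn\rceil.
\]
Every link has at least $\rho n^{k-1}/2$ members inside $V^*$. Choosing greedily, it has at least $\rho n/(2k)$ pairwise disjoint such members.

Keep each vertex of $V^*$ independently with probability $q$. For each link, the expected number of these disjoint members which are kept entirely is at least $q^{k-1}\rho n/(2k)\ge n^{1-\gamma/2}/(2k)$. By Chernoff's bound, and after adding arbitrary vertices, we obtain $X_1\subseteq V^*$ with $|X_1|=t$ such that every link has more than $kn^{1-\gamma}$ disjoint members inside $X_1$. Since $t=o(\rho n)$, we can also greedily choose $t/k$ disjoint edges in $V^*\setminus X_1$. Call their union $X_2$.

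Place the template of Theorem~\ref{thm:template} inside $V^*$, with $J_2=X_1\cup X_2$. Apply Proposition~\ref{prop:absorbers} to the requests one at a time, each time avoiding $Q$ and the earlier absorbers. This is possible because the total number of vertices used is at most
\[
(3k+1)t+120t\rho^{-3k-17}=O(\rho^{12k-17}n)\le b/2,
\]
as $k\ge3$. Let $A$ be the resulting set from Observation~\ref{obs:template}. Since $k\mid t$, we have $k\mid|A|$.

Let $J$ be a graph on $V\setminus A$ with maximum degree at most $n^{1/4}$. Each vertex lies in at most $2n^{k-7/4}$ edges of $\cH-A$ which contain an edge of $J$. By Observation~\ref{obs:delete}, the other edges of $\cH-A$ form a $1$-expander, and by Lemma~\ref{lem:frac} they support a perfect fractional matching. Theorem~\ref{thm:nibble} therefore gives a matching in $\cH-A$ whose set $L$ of uncovered vertices has $|L|\le n^{1-\gamma}$. Note that $k\mid|L|$.

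Greedily match each vertex of $L$ with a member of its link inside $X_1$. This uses $(k-1)|L|\le t$ vertices of $J_2$, and that number is a multiple of $k$. Add edges of the chosen partition of $X_2$ until exactly $t$ vertices of $J_2$ have been used. The rest of $A$ is matchable by Observation~\ref{obs:template}, which completes a perfect matching.
\end{proof}

\section{Clique factors at all densities}\label{sec:all}

Under the condition of Theorem~\ref{thm:clique}\ref{it:all}, every large part of a neighbourhood contains a $K_r$. This gives absorbers of bounded size, so we can use a template of linear size, as in~\cite{HKMP}.

\begin{proof}[Proof of Theorem~\ref{thm:clique}\ref{it:all}]
Choose $\alpha>0$ small in terms of $r$ and $c$, then $\gamma$ small in terms of $\alpha$, and then $\eps$ small in terms of $\gamma$. We work in the $r$-graph $\cH_{K_r}(G)$. By the definition of $\lambda_r(p)$,
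\begin{equation}\label{eq:clique}
\text{every set of at least $\gamma^2pn$ vertices contains a $K_r$.}
\end{equation}
Also $\beta\le\eps p^2n$, by Fact~\ref{fact:lambda}. Applying~\eqref{eq:bij} to single vertices gives $\beta\ge\max\{p,1-p\}\ge1/2$, so $pn\ge\sqrt n$.

Put $t:=\lfloor\alpha n\rfloor$ and place the template at random. By Chernoff's bound, we may assume that every vertex has at least $cpn/2$ neighbours outside $Q$ and at least $cpt$ neighbours in $J_2$.

We use Theorem~\ref{thm:haxell} to find disjoint absorbers of size $2r^2$ outside $Q$. Let $I'$ be a nonempty set of requests and let $|X|\le4r^2|I'|$, so that $|X|\le cn/8$. By Fact~\ref{fact:deg}\ref{it:high}, fewer than $|I'|/40$ vertices have at least $cpn/4$ neighbours in $X$. So in some request $R=\{u_1,\dots,u_r\}$ from $I'$, every vertex has at least $cpn/4$ neighbours in $U:=V(G)\setminus(Q\cup X)$. We find an absorber for $R$ inside $U$.

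Choose disjoint sets $N_a\subseteq N(u_a)\cap U$ of size $\lfloor cpn/(4r)\rfloor$ for $1\le a\le r$. By~\eqref{eq:clique}, we can choose $\lceil n/(4r)\rceil$ disjoint copies of $K_r$ in $U\setminus\bigcup_aN_a$. Order the vertices of each copy, and let $Y_a$ be the set of their $a$th vertices.

Let $Y\subseteq Y_a$ have size at least $\gamma n$. By Fact~\ref{fact:deg}\ref{it:low}, at least half the vertices of $N_a$ have at least $p|Y|/2$ neighbours in $Y$. By~\eqref{eq:clique}, these vertices contain an $r$-clique $C_1$. Pick $u'\in C_1$, an $r$-clique $C_2\subseteq N(u')\cap Y$ and a vertex $w\in C_2$. Then $(C_1\cup C_2)\setminus\{w\}$ is a switcher for $u_a,w$, because both $(C_1\setminus\{u'\})\cup\{u_a\}$ and $(C_2\setminus\{w\})\cup\{u'\}$ are cliques.

As $Y$ was arbitrary, all but at most $\gamma n$ vertices $w\in Y_a$ have a switcher for $u_a,w$ of size $2r-1$ inside $N_a\cup Y_a$. Hence one of the chosen cliques $\{w_1,\dots,w_r\}$ has such a switcher for $u_a,w_a$ for every $a$. This clique and its $r$ switchers are pairwise disjoint, and their union is an absorber for $R$ of size $2r^2$. So Theorem~\ref{thm:haxell} applies, and we obtain a set $A$ as in Observation~\ref{obs:template}.

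Remove copies of $K_r$ from $V(G)\setminus A$ until a set $L$ of at most $\gamma n$ vertices remains. Let $L'\subseteq L$ be nonempty and let $|X|\le2r|L'|$, so that $|X|\le ct/4$. By Fact~\ref{fact:deg}\ref{it:high}, some $v\in L'$ has fewer than $cpt/2$ neighbours in $X$. By~\eqref{eq:clique}, it has a $K_{r-1}$ in its neighbourhood in $J_2\setminus X$. Theorem~\ref{thm:haxell} now covers $L$ by disjoint copies of $K_r$, each using $r-1$ vertices of $J_2$.

We have $(r-1)|L|\le t$ and $(r-1)|L|\equiv|A|\equiv t\pmod r$. By~\eqref{eq:clique} we can add further copies of $K_r$ inside $J_2$ until exactly $t$ of its vertices have been used. Observation~\ref{obs:template} completes the factor.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

We expect that the restriction $p\ge n^{-\xi}$ in Theorem~\ref{thm:clique}\ref{it:exact} can be removed. For fractional factors it is not needed. Indeed, if $\beta\le\eps p\lambda_{r-1}(p)n$ and $n$ is large, then Lemma~\ref{lem:core} shows that $\cH_{K_r}(G)$ is a $1$-expander at any density, and Lemma~\ref{lem:frac} applies. What is missing in the sparse range is a supply of switchers, which we obtained from links that overlap. Lemma~\ref{lem:core} holds with any constant in place of $k+1$, so a positive answer to the following question would remove the restriction.

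\begin{qn}
Is there, for each $k$, a constant $C$ such that a $k$-graph on a large number $n\in k\NN$ of vertices has a perfect matching whenever every set $X$ with $|X|\le(1-1/C)n$ $1$-blocks at most $|X|/C$ vertices?
\end{qn}

The other remaining problem is to determine $\lambda_s(p)$. By Theorem~\ref{thm:clique} and~\cite{BIP}, the optimal exponent for $K_r$-factors lies between $(r+1)/2$ and $r-1$. By Corollary~\ref{cor:tight}, the first undecided case of Theorem~\ref{thm:morris} is now $r=6$. It is equivalent to asking whether there are $K_5$-free $(p,O(p^4N))$-bijumbled graphs on $N$ vertices with $p$ arbitrarily small.

\end{document}
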